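\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\begin{document}

\title{A $(4/3+\epsilon)$-Approximation for the Flip Distance between Triangulations of a Convex Polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The flip distance between two triangulations of a convex polygon equals the rotation distance between the corresponding binary trees. Computing it is NP-hard. The best published polynomial-time approximation factor valid for all inputs is $2$. We present a deterministic polynomial-time $(4/3+\epsilon)$-approximation algorithm. If the triangulations differ in $m$ diagonals and are at distance $d$, it finds a sequence of at most $\min\{2m,\ 2d-m+\epsilon m\}$ flips.
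\end{abstract}

\section{Introduction}

A \emph{flip} in a triangulation of a convex $n$-gon replaces one diagonal by the other diagonal of the quadrilateral formed by its two triangles. The \emph{flip distance} $d(T,T')$ is the least number of flips that transform $T$ into $T'$. Under duality, flips are rotations in binary trees, so $d(T,T')$ is also known as the \emph{rotation distance}.

The study of this distance goes back to Culik and Wood~\cite{CW}. Sleator, Tarjan and Thurston~\cite{STT} showed that its maximum is $2n-10$ for large $n$, and Pournin~\cite{P} extended this to all $n>12$. The problem is fixed-parameter tractable in the distance; see Li and Xia~\cite{LX}. Its complexity remained open for four decades, until Dorfer~\cite{D} proved it NP-hard.

A $2$-approximation is easy. If $T$ has $m$ diagonals that are not in $T'$, then $m\le d(T,T')\le 2m$, and Cleary and St.~John~\cite{CS} attain the upper bound in linear time. Li and Zhang~\cite{LZ} obtained better factors for restricted inputs, for example $2-2/(4(\Delta-1)(\Delta+6)+1)$ when at most $\Delta$ diagonals meet at a vertex. Whether a factor below $2$ can be guaranteed in general is stated as an open problem in~\cite{D}.

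\subsection{Our contribution}

We answer this question by giving a $(4/3+\epsilon)$-approximation algorithm. Its running time is a polynomial whose degree does not depend on $\epsilon$.

We start from the method that Karpinski, Lingas and Sledneu~\cite{KLS} used to count triangulations approximately. They split a triangulation recursively by the balanced cheap cuts of Adamaszek and Wiese~\cite{AW}, treat small cells exhaustively, and combine the cells by dynamic programming. The cuts destroy a small fraction of the triangulation, and the error is charged to the destroyed part. We apply this method to the planar graph formed by $T$, $T'$ and the boundary of the polygon. There are two obstacles.

First, a recursion of logarithmic depth leaves cells with at least logarithmically many boundary vertices, which leads to quasi-polynomial time. We first organize the diagonals into \emph{stacks} of constant height. Cheap cuts are then needed only in graphs of polylogarithmic size, and the cell boundaries have size $O(\log\log n)$.

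Second, a shortest flip sequence need not respect the cuts. We show that it can be made to respect them at the price of one extra flip, on average, per diagonal that it uses outside $T\cup T'$. There are $d(T,T')-m$ such diagonals, which gives the bound in the abstract.

Our choices of scales use the shifting technique~\cite{B}. The slicing of stacks resembles the splitting of train tracks, and their merging resembles Bor\r{u}vka's algorithm. Lemma~\ref{lem:frame} is in the spirit of the common-diagonal lemma of~\cite{STT} and the typical sequences of~\cite{BK}.

\subsection{Organization of the paper}

Section 2 fixes the notation. Section 3 constructs the cuts. Section 4 describes the algorithm, and Section 5 bounds its running time. Section 6 compares its output with a shortest flip sequence. The main result is derived in Section 7, and Section 8 contains closing remarks.

\section{Preliminaries}

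A triangulation is identified with its set of $n-3$ diagonals. A non-crossing set $A$ of diagonals divides the polygon into \emph{faces}. We write $A[B]$ for the diagonals of $A$ with both ends in a vertex set $B$. An \emph{arc} is a set of consecutive vertices. The \emph{fan} at $v$ consists of all diagonals incident with $v$.

\begin{fact}[\cite{CW,STT}]\label{fact:fan}
(a) A triangulation of a convex polygon can be turned into the fan at $v$ by flipping once each diagonal not incident with $v$.
(b) A shortest flip sequence never flips a diagonal common to its first and last triangulations.
\end{fact}

Applying (a) in the faces of $U\cap U'$ gives a sequence of at most $|U\triangle U'|$ flips from $U$ to $U'$. We shall therefore also allow a \emph{jump} from $U$ to an arbitrary $U'$. A jump has \emph{length} $|U\triangle U'|$, and a flip has length $1$.

\begin{fact}[\cite{LT}]\label{fact:sep}
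In a planar graph with $\nu$ vertices and a nonnegative measure on them, one can find in polynomial time $O(\sqrt\nu)$ vertices whose removal leaves no component with more than two thirds of the measure.
\end{fact}

We use tree decompositions in the standard sense. Recall that the pairs of vertices that share a bag form a chordal graph. Our version of the cuts of~\cite{AW} allows some edges to be indestructible.

\begin{definition}
Let $\Gamma$ be a graph with a measure on its vertices. Suppose that each edge is \emph{rigid} or \emph{soft}, and that the soft edges have nonnegative weights. A \emph{balanced $\alpha$-cheap $l$-cut} consists of at most $l$ vertices and a set of soft edges with at most an $\alpha$ fraction of the total weight, whose removal leaves no component with more than two thirds of the measure.
\end{definition}

Until Section 7, we assume that $T\cap T'=\emptyset$, that $1/\delta\ge2$ is a fixed integer, and that $n$ is sufficiently large in terms of $\delta$. We put $d=d(T,T')$, so $d\le2n$. The constants in $O(\delta n)$ and all hidden constants in Section~\ref{sec:lists} are absolute. Others may depend on $\delta$.

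\section{Cheap cuts}

Let $H$ be the graph formed by the boundary of the polygon, $T$ and $T'$. We shall reduce its treewidth by deleting few diagonals and no boundary edges.

\subsection{Narrow graphs}

Call $\Gamma$ \emph{$c$-narrow} if it is planar, its spanning subgraph of rigid edges has at most $c$ components, and its vertices are given in an order in which at most $c$ rigid edges leave any prefix.

\begin{lemma}\label{lem:cut}
For $0<\alpha<1$ and any measure, a balanced $\alpha$-cheap $O(c^2/\alpha)$-cut of a $c$-narrow graph can be found in polynomial time.
\end{lemma}

\begin{proof}
Let $b\ge2$. Split the order greedily into $O(b)$ consecutive blocks so that each block with more than one vertex has at most a $1/b$ fraction of the measure and is incident with at most a $1/b$ fraction of the weight. At most $2c$ rigid edges leave a block, so the rigid edges inside it divide it into at most $3c$ components. Contract these components and apply Fact~\ref{fact:sep}. The separator has $O(\sqrt{cb})$ nodes.

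If a separator node is a single vertex, put it in the cut. Otherwise put in the cut its incident soft edges and its at most $2c$ outside rigid neighbours. This cut is balanced. It has $O(c\sqrt{cb})$ vertices and an $O(\sqrt{c/b})$ fraction of the weight. Take $b=\Theta(c/\alpha^2)$.
\end{proof}

\begin{lemma}\label{lem:narrow}
Given a $c$-narrow graph with $\nu$ vertices, one can in polynomial time delete soft edges with at most a $\delta$ fraction of the weight and find a tree decomposition of the rest of width $O(c^2\delta^{-1}\log(\nu+1))$.
\end{lemma}

\begin{proof}
Let $l=O(c^2/\alpha)$ be the bound in Lemma~\ref{lem:cut}. We recursively process a vertex set $V$ whose set $W$ of outside neighbours has size at most $6l$. Initially $V$ contains all vertices.

Give weight zero to the edges not incident with $V$. Apply Lemma~\ref{lem:cut} to the whole graph twice, with the counting measures on $V$ and on $W$. Let $Y$ be the set of vertices of the two cuts. Delete the cut edges incident with $V$, create the bag $W\cup(Y\cap V)$, and recurse on the components of $V\setminus Y$. Each has at most $2|V|/3$ vertices and at most $2l+2|W|/3\le6l$ neighbours, all in the new bag.

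Sets processed at the same depth are disjoint and non-adjacent, so each depth loses at most a $2\alpha$ fraction of the weight. Take $\alpha=\Theta(\delta/\log(\nu+1))$.
\end{proof}

\subsection{Stacks}

Choose an integer $u$ with $(1-\delta)^u\le\delta$, and put
\[
\ell=2^{u+1},\qquad R=\lceil\delta^{-1}\ln(10\log n)\rceil,\qquad G=11\ell\,c_0^{R+1}\lceil\log n\rceil^2 .
\]
Here $c_0$ is an integer, specified below, that depends only on $\ell$. Thus $G=\log^{O(1)}n$.

\paragraph{Threads.}
Open the boundary at one edge and lay it on a line. Draw $T$ above the line and $T'$ below it. Split each vertex into consecutive copies, without creating crossings, so that each copy is an end of at most one diagonal. At most $5n$ copies are needed. Represent the $j$-th copy by $(2j-1,2j)\subset[0,10n]$.

A \emph{thread} is a semicircle above or below the line. A \emph{band} is a family of nested threads on one side, given by a decreasing piecewise linear bijection between two disjoint intervals. Replace each diagonal by the linear band between its two unit intervals, and spread \emph{mass} $1$ uniformly over it. The \emph{span} of the diagonal is the outer diameter of this band.

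Delete the diagonals for which $\lfloor\log_G(\text{span})\rfloor$ has the least frequent residue modulo $1/\delta$. There are at most $2\delta n$ of them. We can then choose powers $\lambda_0>\dots>\lambda_h$ of $G$ with
\[
\lambda_{i-1}/\lambda_i=G^{1/\delta},\qquad \lambda_1\le10n<\lambda_0,\qquad \lambda_h\le1<\lambda_{h-1},
\]
such that each remaining span lies in some $[\lambda_i,\lambda_{i-1}/G)$. This $i$ is the \emph{class} of the diagonal and of its threads. We have $h\le2+\log_G(10n)\le\log n$.

On each side, the diagonals of class $i$ form a forest under nesting, with at most $10n/\lambda_i$ leaves. Whenever a diagonal has exactly one child in this forest, fill the space between them with a linear band of class $i$ and mass zero, called a \emph{filler}. The threads of class $i$ then form $O(n/\lambda_i)$ bands.

Let $\mathcal L_0=\emptyset$. Obtain $\mathcal L_i$ from $\mathcal L_{i-1}$ by removing each filler whose region contains a diagonal of class $i$, and adding all threads of class $i$. Only $O(n/\lambda_i)$ fillers are removed. Every point of the line has at most one thread of $\mathcal L_i$ on each side. Hence $\mathcal L_i$ is a graph of maximum degree two on these points.

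\paragraph{The process.}
We maintain a growing finite set of \emph{marks}, which divides $[0,10n]$ into open intervals. Threads ending at marks are discarded. Each thread in use is either \emph{glued} or \emph{pending}.

The intervals are partitioned into \emph{stacks}. A stack is a sequence of at most $\ell$ intervals in which any two consecutive ones are joined by a glued band that covers both. These bands alternate sides, and there are no other glued threads. Thus a stack has two free interval sides, its \emph{ports}. The pending threads form finitely many bands, each attached to one port at either end. Every band has a single class. A pending thread is \emph{external} if its ends lie in different stacks.

To \emph{slice} at a point is to mark all points on the path of glued threads through it. This divides one stack into two and creates at most two more pending bands.

Initially there is one interval and no thread is in use. Phase $i=1,\dots,h$ starts by discarding the threads of class $i$ that pass over a mark. It then slices at the multiples of $\lambda_i$ and at the corners of the fillers in $\mathcal L_{i-1}\setminus\mathcal L_i$. It discards these fillers and makes the remaining threads of class $i$ pending. After this preparation, it repeats the following \emph{round}.
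\begin{enumerate}
\item Choose one port of each stack so that the external bands between chosen ports carry at least a quarter of the external mass. Call these bands \emph{selected}. A random choice achieves this on average, so the method of conditional expectations applies.
\item With probability $\delta$, discard all external threads and end the phase.
\item Slice at the corners of the selected bands. Each selected band now covers a whole port at either end, and each stack meets at most one of them. Glue these bands, merging stacks in pairs.
\item While some stack has more than $\ell$ intervals, discard one of its glued bands of largest class.
\end{enumerate}
The process aborts if a phase completes $R$ rounds without ending.

Let the \emph{size} be the number of stacks plus the number of pending bands. A round makes at most four slices per selected band, and Step 4 breaks a stack into at most $2\ell$ parts. The preparation makes $O(n/\lambda_i)$ slices and adds $O(n/\lambda_i)$ bands, and each mark splits at most two of these. So for a suitable $c_0=c_0(\ell)$, the size $s_i$ after phase $i$ satisfies $s_i\le c_0^{R+1}(s_{i-1}+n/\lambda_i)$. By induction, $s_i\le11c_0^{R+1}n/\lambda_i$ for $i\ge1$. The number of intervals after phase $i$ is therefore at most
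\begin{equation}\label{eq:intervals}
\frac{Gn}{\lambda_i\log^2n}.
\end{equation}
Let $X$ be the sum, over all rounds, of the external mass at the start of the round.

\begin{lemma}\label{lem:loss}
One can find deterministically in polynomial time an execution that does not abort, discards mass $O(\delta n)$, and has $\delta X=O(\delta n)$.
\end{lemma}

\begin{proof}
In expectation, a round glues at least an eighth of the external mass. No thread is glued twice and the total mass is at most $2n$, so $\mathbb E X\le16n$. Hence Step 2 discards expected mass at most $16\delta n$.

The threads of class $i+1$ over any one mark have mass at most $\lambda_i/G$. By~\eqref{eq:intervals}, the preparations discard mass at most $n/\log n$ in total.

For Step 4, fix a path $A$ of $2^u$ threads. Suppose that at some moment all of them are glued. A round uses only one port of each stack, so each subpath of $A$ has a unique thread that was glued last. By induction, a subpath glued in $j$ distinct rounds has fewer than $2^j$ threads. Thus threads of $A$ were selected in more than $u$ rounds. None of the first $u$ such rounds ended its phase, since that would have discarded a thread of $A$. The selection precedes the coin toss, so this has probability at most $(1-\delta)^u\le\delta$.

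Now suppose that Step 4 discards a thread $e$ of class $j$. Then a path of $2^u$ glued threads continues $e$ at one of its ends. They all have class at most $j$, so they belong to $\mathcal L_j$. The graph $\mathcal L_j$ does not depend on the coins, and it contains at most two such paths. Hence Step 4 discards $e$ with probability at most $2\delta$.

The probability of aborting is at most $h(1-\delta)^R\le1/10$, so the required execution exists. An execution is determined by the number of rounds in each phase. We try all $R^h\le G^h\le10nG^2$ possibilities. Each uses $n\log^{O(1)}n$ marks. Their coordinates have polylogarithmic bit length, as each arises through $O(\ell Rh)$ affine maps with $O(\log n)$-bit coefficients.
\end{proof}

\begin{theorem}\label{thm:width}
In polynomial time, one can delete $O(\delta n)$ diagonals from $H$ and find a tree decomposition of the remaining graph of width $O(\log\log n)$.
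\end{theorem}

\begin{proof}
Take the execution from Lemma~\ref{lem:loss}. A thread \emph{survives} if it belongs to a diagonal and is never discarded. After every phase, each surviving thread has both ends in one stack. If its class is still to come, both ends lie in one interval.

Let $S$ be a stack after phase $i-1$. Its glued bands identify all its intervals with the first one. The image of a subinterval under this identification is its \emph{range}. Define a planar graph $\Gamma_S$ on the intervals after phase $i$ that lie in $S$. Two of them are joined by a rigid edge if they are consecutive within an interval of $S$, or if they have equal ranges and a surviving thread joins them. Any other pair joined by surviving threads gets a soft edge, weighted by the mass of those threads. Ordering the vertices by the left ends of their ranges shows that $\Gamma_S$ is $2\ell^2$-narrow.

We claim that every thread of a soft edge was external in some round of phase $i$. A thread glued before this phase joins equal ranges, and a thread glued during it was external. Consider a thread that is pending and not external at the start of every round. At the first round, its end intervals are equal or are joined by a chain of bands inherited from $S$. Slicing between its ends, or breaking this chain, would make it external, because a round never merges two slices of the same stack. So such a chain persists and the ranges are equal. This proves the claim. The total weight in all graphs $\Gamma_S$ is therefore at most $X$.

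If $\Gamma_S$ has more than $G^{2+1/\delta}$ vertices, discard all threads in $S$, which reduces $\Gamma_S$ to a union of paths. This costs mass at most $\ell\lambda_{i-1}$ per stack, and by~\eqref{eq:intervals} at most $n/\log^2n$ per phase. To every other $\Gamma_S$ apply Lemma~\ref{lem:narrow}, and discard the threads of the deleted edges. This costs at most $\delta X$. Each $\Gamma_S$ now has a tree decomposition of width $O(\log G)$.

Delete the $O(\delta n)$ diagonals with no thread left, and choose one remaining thread of every other diagonal. Let $H^*$ be the path through the marks and the ends of the chosen threads, together with these threads. Apart from one boundary edge, what remains of $H$ is a minor of a subdivision of $H^*$. It suffices to decompose $H^*$.

An \emph{$i$-group} is a maximal set of intervals after phase $i$ connected by chosen threads. It has at most $\ell$ intervals. By downward induction on $i$, we decompose the part of $H^*$ on each $i$-group so that one bag contains all endpoints of its intervals. For $i=h$ a single bag suffices, since the intervals have length at most $1$.

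For an $(i-1)$-group $g$ in a stack $S$, restrict the decomposition of $\Gamma_S$ to the intervals in $g$. In each bag, replace every interval by the endpoints of all intervals of its $i$-group, and add the endpoints of the intervals of $g$. The bags containing a given mark form a subtree, because $i$-groups are connected in $\Gamma_S$ and consecutive subintervals are adjacent. Attach the decompositions of the $i$-groups. The width is $O(\ell\log G)=O(\log\log n)$.
\end{proof}

\section{Dynamic programming}

We may assume that the decomposition from Theorem~\ref{thm:width} has $O(n)$ nodes of degree at most three, and bags of size at most $k=O(\log\log n)$. We coarsen it as in~\cite{F}. Repeatedly contract a tree edge, uniting its two bags, if one end has degree at most two and the two ends together comprise at most $\sqrt{\log n}$ original nodes. Degrees stay at most three. At the end, at least half of the nodes have degree at most two, and each of these together with a neighbour comprises more than $\sqrt{\log n}$ original nodes.

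We obtain $N=O(n/\sqrt{\log n})$ bags $B_t$, our DP cells. Each has at most $\log n$ vertices, and adjacent bags share at most $k$ vertices.

A vertex is \emph{private} if it lies in only one bag, and a \emph{terminal} otherwise. A bag has at most $3k$ terminals. A \emph{terminal diagonal} joins two terminals. A diagonal is \emph{local} if its ends share a bag, and a triangulation is local if all its diagonals are. By chordality, every non-triangular face of a non-crossing set of local diagonals has a local diagonal. So we can extend the local diagonals of $T$ and of $T'$ to local triangulations $T_0$ and $T_0'$. These differ from $T$ and $T'$ in $O(\delta n)$ diagonals.

A \emph{state} of a node $t$ is a set $U[B_t]$, where $U$ is a local triangulation. A \emph{walk} at $t$ is a sequence of states from $T_0[B_t]$ to $T_0'[B_t]$. A step from $A$ to $A'$ costs $1$ if it flips a diagonal between two triangular faces of $A$. Otherwise it costs $|A\triangle A'|$. The \emph{trace} of the walk on a tree edge $st$ is its restriction to $B_s\cap B_t$, with consecutive repetitions suppressed. A family of walks, one per node, is \emph{compatible} if on each tree edge the two traces are equal and have at most $2k^2$ terms. Algorithm 1, shown in Fig.~\ref{fig:alg}, finds a cheapest compatible family.

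\begin{figure}[ht]
\begin{algorithmic}[1]
\REQUIRE Triangulations $T,T'$ with no common diagonal, and $\delta$.
\ENSURE A flip sequence from $T$ to $T'$.
\STATE Compute the bags, $T_0$ and $T_0'$, and root the tree.
\FOR{each node $t$, children first, and each trace $\sigma$ with at most $2k^2$ terms on its parent edge (a dummy trace at the root)}
\STATE $D(t,\sigma)\leftarrow\infty$;
\FOR{each choice of such traces $\sigma_s$ on the edges to the children $s$ of $t$}
\STATE $x\leftarrow$ least cost of a walk at $t$ with traces $\sigma$ and $(\sigma_s)$;
\STATE $D(t,\sigma)\leftarrow\min\{D(t,\sigma),\ x+\sum_sD(s,\sigma_s)\}$;
\ENDFOR
\ENDFOR
\STATE Convert a cheapest compatible family into flips by Lemma~\ref{lem:sound}.
\STATE Add flips from $T$ to $T_0$ and from $T_0'$ to $T'$ by Fact~\ref{fact:fan}(a).
\end{algorithmic}
\caption{Algorithm 1 for finding a short flip sequence.}
\label{fig:alg}
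\end{figure}

\begin{lemma}\label{lem:sound}
A compatible family of total cost $x$ can be converted in polynomial time into a sequence of at most $x$ flips from $T_0$ to $T_0'$.
\end{lemma}

\begin{proof}
Let $V_1,V_2$ be the unions of the bags on the two sides of a tree edge, and let $Z=V_1\cap V_2$. Suppose that local triangulations $U,U'$ satisfy $U[Z]=U'[Z]$. Each triangle of $U$ lies within $V_1$ or within $V_2$. Inside a face of $U[Z]$, adjacent triangles share a vertex outside $Z$. Hence the vertex set of a non-triangular face is contained in exactly one of $V_1,V_2$. It follows that $U[V_1]\cup U'[V_2]$ is a local triangulation.

Extend every state of every walk to a local triangulation. Process the tree edges one at a time. Synchronize the two sequences at an edge by inserting repetitions, which is possible since their traces agree, and combine them term by term as above. We obtain a sequence from $T_0$ to $T_0'$ whose restrictions are the given walks, up to repetitions.

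For consecutive terms $U,U'$, consider a face of $U\cap U'$ that contains $j$ diagonals of $U$. If $j=1$, it needs one flip. If $j>1$, it needs at most $2j$ flips. Every changed diagonal lies in a bag. A node that pays $1$ for a flip sees changes in only one face, and that face has $j=1$. Every other node pays for each changed diagonal in its bag. So the costs cover all the flips.
\end{proof}

Call a sequence of flips and jumps from $T_0$ to $T_0'$ \emph{tame} if all its triangulations are local, and each terminal diagonal is added or removed at most four times, always in a jump.

\begin{lemma}\label{lem:complete}
If there is a tame sequence of length $x$, then Algorithm 1 outputs at most $x+O(\delta n)$ flips.
\end{lemma}

\begin{proof}
Restrict the sequence to the bags. Each trace has at most $4\binom k2+1\le2k^2$ terms. A diagonal with a private end lies in only one bag. In a flip, both diagonals have a private end, so the whole quadrilateral lies in their bag and the flip costs $1$. Changes of terminal diagonals cost $O(k^2N)=o(n)$ in total. Thus there is a compatible family of cost at most $x+o(n)$. Apply Lemma~\ref{lem:sound}. The last line of the algorithm adds $O(\delta n)$ flips.
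\end{proof}

\section{Time complexity}

There are $2^{O(b)}$ non-crossing sets of diagonals on $b$ vertices in convex position. So a node has polynomially many candidate states. A candidate $A$ is a state of $t$ exactly when the polygon can be triangulated with local diagonals that cross nothing in $A$ and either belong to $A$ or have an end outside $B_t$. The usual cubic dynamic program over arcs decides this.

A tree edge has $2^{O(k^3)}=n^{o(1)}$ possible traces. For given traces at a node, a cheapest walk is a shortest path in the graph whose vertices are states equipped with a position in each trace. This graph has polynomial size. Here and in Section 3, $\delta$ affects only factors of order $n^{o(1)}$. We have proved the following.

\begin{lemma}\label{lem:time}
Algorithm 1 is deterministic and runs in polynomial time. The degree of the polynomial does not depend on $\delta$.
\end{lemma}

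\section{Approximation factor}

Fix a shortest flip sequence $T=U_0,\dots,U_d=T'$. By Fact~\ref{fact:fan}(b), each diagonal that occurs in it is present during a single interval of times, its \emph{life}. At most $3n$ diagonals occur. We shall turn this sequence into a tame one. The construction is used only in the analysis.

\subsection{Separating the bags}

We select some diagonals to be \emph{kept}, and let $K_\tau$ be the set of kept diagonals in $U_\tau$. We also give each local terminal diagonal $f$ a possibly empty interval $J_f$ of times, and put $F_\tau=\{f:\tau\in J_f\}$.

\begin{lemma}\label{lem:frame}
These choices can be made so that the following hold.
\begin{enumerate}
\item[(a)] Every kept diagonal is local and has a private end. All such diagonals of $T$ and $T'$ are kept.
\item[(b)] Each $K_\tau\cup F_\tau$ is non-crossing, and no further local terminal diagonal can be added to it without a crossing.
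\item[(c)] If a local diagonal of $U_\tau$ with a private end is not kept, then it crosses a terminal diagonal that crosses nothing in $K_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with all local diagonals that have a private end kept, and with all $J_f$ empty. Suppose that $f$ can be added at time $\tau$. Extend $J_f$ to the smallest interval that also contains $\tau$. Drop the kept diagonals, and empty the intervals $J_g$, that now conflict with $f$.

Every life or interval removed in this way lies strictly between $\tau$ and the former $J_f$. Hence (a) is preserved, and $\sum_fn^{2|J_f|}$ increases. So the procedure stops, and then (b) holds. When a diagonal is dropped, $f$ witnesses (c) throughout its life. It remains a witness because the kept set only shrinks.
\end{proof}

Fix $\tau$, and consider the graph formed by $K_\tau$ and the boundary. Let $C$ be a component of its subgraph on the private vertices. The polygon $P$ spanned by $C$ and its neighbours is a \emph{room}. Its vertices lie in the bag that contains $C$, and we call it a room of that bag. As $C$ is connected, we have the following property.
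\begin{itemize}
\item[$(*)$] If a segment between two vertices outside $C$ crosses nothing in $K_\tau$, then $P$ lies weakly on one side of it.
\end{itemize}
By $(*)$ and Lemma~\ref{lem:frame}(c), every diagonal of $U_\tau$ from $C$ to a vertex of $P$ is kept.

\begin{lemma}\label{lem:rooms}
The faces of $F_\tau$ are the rooms and some triangles on terminals. A face of $K_\tau\cup F_\tau$ inside a room has at most two terminals. If it has two, they form a side of the room. If it has fewer, it is a triangle of $U_\tau$.
\end{lemma}

\begin{proof}
A side of $P$ that is not a boundary edge joins two terminals. By $(*)$, nothing in $K_\tau\cup F_\tau$ crosses it, so it belongs to $F_\tau$. By $(*)$ again, no element of $F_\tau$ is a diagonal of $P$. Thus $P$ is a face of $F_\tau$. The other faces have no private vertex, and they are triangles by chordality and Lemma~\ref{lem:frame}(b).

By $(*)$, any two terminals of a face inside $P$ form a side of $P$. Since $P$ has a private vertex, there cannot be three. A face with fewer than two terminals is bounded by kept diagonals and boundary edges. Any diagonal of $U_\tau$ inside it would be kept, so it is a triangle.
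\end{proof}

A face with two terminals inside a room is a \emph{list face}. Its private vertices form a \emph{list}, which we read clockwise, or from left to right. The two terminals are the \emph{sentinels} of the list. The sides between terminals are non-crossing, so a bag has at most $12k$ lists at a time.

A step $\tau\to\tau+1$ is \emph{critical} for a bag $B$ if $F_\tau[B]\ne F_{\tau+1}[B]$. There are at most $9k^2$ such steps. In every other step the rooms of $B$ stay the same. Such a step is an \emph{operation} of $B$ if it removes or creates a kept diagonal in one of these rooms. By Lemma~\ref{lem:rooms}, there are three kinds of operations.
\begin{itemize}
\item An \emph{insertion} removes a kept diagonal and creates one that is not kept. A triangle merges with a list face, so one vertex enters the list.
\item A \emph{deletion} is the reverse of an insertion.
\item An \emph{exchange} replaces a kept diagonal by a kept one. The quadrilateral lies in one room, and its sides are kept diagonals or sides of the room. So this is a flip between two triangular faces. It can affect a list only by replacing its sole vertex.
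\end{itemize}

\begin{lemma}\label{lem:ops}
(a) All bags together have at most $d$ operations. At most $2(d-n)+O(\delta n)$ of these are insertions or deletions.
(b) In any step, an arc of private vertices that avoids the flipped quadrilateral keeps its nonempty intersections with the lists.
\end{lemma}

\begin{proof}
(a) A step is an operation of at most one bag. The flips that create $K_d$ are not insertions, and those that remove $K_0$ are not deletions. By Lemma~\ref{lem:frame}(a), both sets have at least $n-O(\delta n)$ elements, since $T$ and $T'$ have $O(kN)$ terminal diagonals.

(b) By Lemma~\ref{lem:rooms}, the faces of $K_\tau$ with fewer than two terminals are triangles. Its other faces are cut by $F_\tau$ into list faces and triangles on terminals, and these cuts do not divide the arc. So the intersections in question are those with the faces of $K_\tau$ that have at least two terminals. The arc lies beyond a side $e$ of the quadrilateral, and the kept diagonals there do not change. A face that meets the arc can change only if $e$ is one of its diagonals. It then has at least two terminals both before and after the step.
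\end{proof}

\subsection{Triangulating the list faces}\label{sec:lists}

If each list face is triangulated by a fan, an operation needs at most one flip. However, a critical step may cut the lists and join them in new ways. Before such a step we therefore \emph{park} the list vertices, by attaching them to nearby private vertices. Parking a vertex and bringing it back costs two flips. We save half of this by choosing the apex of each fan so that the vertices on one side are already parked.

\begin{lemma}\label{lem:lists}
Let a bag $B$ have $o$ operations, of which $o'$ are insertions or deletions. Give each private vertex of $B$ a weight equal to one plus the number of kept diagonals at it. Put $M_j=(1000k^2/\delta)^{11^j}$, and let $w$ be the total weight plus $M_{1/\delta}^3$.

Then triangulations of the rooms of $B$, with no terminal diagonal inside a room, can be maintained from time $0$ to time $d$ by flips and jumps of total length at most
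\[
o+o'/2+O(\delta w).
\]
Each critical step is a single jump. The first and last triangulations omit only $O(\delta w)$ of the diagonals of $K_0$ and $K_d$ in these rooms.
\end{lemma}

\begin{proof}
\emph{Scales.} An \emph{element} is an occurrence of a vertex in a list, from its entry to its exit. By Lemma~\ref{lem:ops}(b), elements continue through a critical step, except at the four vertices of the flip. There we let them exit and new ones enter. There are at most $w$ operations and $O(w)$ elements.

The \emph{duration} of an element is the number of operations of $B$ from its entry to its exit. If a kept diagonal cuts off an arc of private vertices of $B$, ends included, its \emph{reach} is the weight of that arc. Choose $M=M_j$ with $0\le j<1/\delta$ such that only $O(\delta w)$ elements and diagonals have their duration or reach in
\begin{equation}\label{eq:gap}
(w/M^{11},\ w/M].
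\end{equation}
Note that $w\ge M^{33}$ and $1/M\le\delta$.

Declare \emph{special} the vertices of the flips at critical steps. Add at most $M$ further special vertices so that every maximal arc of non-special private vertices of $B$ has weight at most $w/M$. These arcs are the \emph{segments}, and there are at most $2M$ of them. A \emph{run} is a nonempty intersection of a list with a segment. Between consecutive critical steps there are at most $M^2$ pairs of a list and a segment.

Cut time at the critical steps, and at additional idle steps, into $O(M^4)$ \emph{epochs} with at most $w/M^4$ operations each. Runs pass unchanged from one epoch to the next.

\medskip
\emph{Junctions.} The \emph{hull} of a run is the arc from its first to its last vertex. An \emph{episode} is a vertex together with a maximal time interval during which it lies in the hull of a given run.

Fix an epoch. A run is \emph{steady} if some vertex lies in its hull throughout the epoch. These vertices form an arc, the \emph{base} of the run. An episode of a steady run outside the base is \emph{old} if it includes the first moment of the epoch, and \emph{new} if it includes the last.

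The bases and sentinels cut a list into \emph{junctions}. Let a junction lie between $p$ and $p'$, where $p$ ends a base or is a sentinel, and $p'$ starts a base or is a sentinel. Its \emph{left wing} consists of the vertices after $p$, in the same hull, whose current episodes are old or new. Its \emph{right wing}, before $p'$, is defined symmetrically. A sentinel has no wing. The other elements of the junction lie between the wings and are called \emph{middle} elements.

If $l(\tau)$ is the first vertex of the run at $p'$, the right wing starts at
\[
q(\tau)=\min\Bigl\{\max_{s\le\tau}l(s),\ \max_{s\ge\tau}l(s)\Bigr\},
\]
where $s$ ranges over the epoch. If $p'$ is a sentinel, put $q(\tau)=p'$. Thus the right wing first consists of old episodes and shrinks until $q(\tau)=p'$. It then grows and consists of new episodes. The left wing behaves in the same way.

\medskip
\emph{Pins and stakes.} We make some episodes \emph{pins}. For every epoch, take the episodes of the two ends of each base, and of the two ends of each run at the first and last moments. This gives $O(M^6)$ initial pins.

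We then apply the following rule exhaustively. Suppose that a pin begins or ends in a left wing, in a step $\tau\to\tau+1$. This step does not change $q(\tau)$. If $q(\tau)\ne p'$, its current episode becomes a pin in these two cases:
\begin{itemize}
\item the pin in the left wing begins, and the episode of $q(\tau)$ is old;
\item the pin in the left wing ends, and the episode of $q(\tau)$ is new.
\end{itemize}
In the other two cases it becomes a \emph{stake}, which triggers nothing.

A pin created in the first case ends in a right wing, so its end triggers nothing, and it can trigger the rule only by beginning in an earlier epoch. The second case is the same with time reversed. Hence each initial pin starts at most two chains, each with at most one link per epoch. There are $O(M^{10})$ pins and stakes in all. By construction, the vertex of each pin or stake is in its list at some moment of the episode.

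We want this vertex $v$ to be in the list throughout the episode. So during the episode we \emph{suspend} every kept diagonal that lies within the segment and passes over $v$. This merges a chain of triangles into the list face and puts $v$ in the list. No hull changes. Each suspended diagonal has reach at most $w/M$, and at most $2w/M^{11}$ diagonals of reach at most $w/M^{11}$ pass over one vertex. By~\eqref{eq:gap}, only $O(\delta w)$ diagonals are ever suspended.

An episode that suspends a diagonal includes a moment outside the life of that diagonal. So a diagonal is suspended only on an initial part and a final part of its life, and its status changes $O(1)$ times. Consequently, all but $O(\delta w)$ elements of the modified lists are \emph{genuine}, meaning that they are elements of the original lists with the same entry and exit.

From now on we use the modified lists. Cut the epochs into $O(M^{10})$ \emph{periods} at the steps where a pin or stake begins or ends. Within a period, each operation is still an insertion, a deletion or an exchange, or it has no effect. Here we use that if neither diagonal of an exchange is suspended, then no side of its quadrilateral is.

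\medskip
\emph{The triangulations.} In a period, the \emph{corners} are the sentinels, the current pins and stakes, and up to three middle elements per junction, specified below. There are $O(M^{10})$ of them. They cut the lists into \emph{sections}. We give each section an \emph{apex}, which is a corner, and join the apex to all vertices of the section, ends included. The remaining faces have only corners as vertices and are triangulated arbitrarily. Then each operation within the period takes at most one flip.

A \emph{batch} is the part of a run between consecutive pins. It is \emph{parked} if its left pin is the apex of all its sections. Between epochs all batches are parked, and the special vertices count as corners. At these moments the ends of every run are pins, so every element is a corner or lies in a batch.

During an epoch, the \emph{leader} of a junction is the rightmost current pin of its left wing, or $p$ if there is none. The leader first moves left through old pins until it reaches $p$, and then moves right through new pins. The \emph{owner} of an old episode in the right wing is the leader at the time when the episode ends. The owner of a new one is the leader at the time when it begins. Along the right wing, the owner changes only at pins and stakes. Let $c$ be the rightmost value taken by $q$ while the present leader leads. It is a corner. We assign apexes as follows.
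\begin{enumerate}
\item The batches in the bases, and those between $p$ and the leader, are parked.
\item The sections between the leader and $c$ have the leader as their apex, with the exception in item 4.
\item A section between $c$ and $p'$ has its owner as its apex if the owner is $p$ or a current pin. Otherwise its batch is parked.
\item If some middle elements last through the whole period, the first and the last of them are corners. The sections between these two have as their apex one such element, the \emph{hub}. The previous hub is retained if it lasts through the period. Otherwise we choose the one that exits last.
\end{enumerate}
In item 3, the farther right a section lies, the farther left its owner lies, as long as the owner is available. The parked sections lie to the right of all these. They start at a pin, by the two cases of the rule for pins. So the assignment is well defined and its diagonals do not cross.

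\medskip
\emph{Transitions.} A \emph{transition} takes place between consecutive periods and at either end of an epoch. Consider how the apex of an element that is not a corner changes in the transitions of one epoch.

In a base or a left wing, the apex is always the nearest pin to the left. It does not change, since episodes closer to the base last at least as long.

In a right wing, the apex changes at most once. An element with an old episode is unparked at the start of the epoch or when its owner's pin begins. An element with a new episode is parked when its owner's pin ends or at the end of the epoch. We call these changes \emph{payments}. By the rule for pins, the elements that pay in a transition fill whole batches.

A middle element changes its apex at most three times. Apart from its first and last transitions, it lasts through the periods on both sides, so its apex is the hub. Once a new hub is chosen, that hub lasts at least as long as the element does.

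To park a batch, take the triangles of the list face that are incident with its inner vertices. They form a convex polygon, each of whose diagonals ends at an inner vertex. Turn it into the fan at the left pin by Fact~\ref{fact:fan}(a). If no inner vertex is an apex, this takes one flip per non-corner element, plus $O(M^{10})$ flips for diagonals between corners.

Let $A$ and $A'$ be the triangulations before and after a transition. In $A$, park the batches that pay for being parked. In $A'$, park the batches that pay for being unparked. We go from $A$ to the first result, jump to the second, and reverse the flips to reach $A'$. Every diagonal involved is kept, or joins an element to its apex, or joins two corners. So the jump has length $O(M^{10})$, plus $O(1)$ for each middle element that changes its apex and for each diagonal suspended or restored. Likewise, a critical step is a jump of length $O(M^{10})$ between two fully parked triangulations.

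The total length is therefore at most
\[
o+(\text{number of payments})+O(\mu)+O(\delta w)+O(M^{30}),
\]
where $\mu$ counts the pairs of an epoch and a middle element present at one of its transitions.

\medskip
\emph{Bounding $\mu$.} Special vertices contribute $O(M^{12})$. Any other middle element enters or exits during the epoch, since otherwise its vertex would lie in a base. So it is counted at most twice, and we may restrict attention to genuine elements.

Those of duration at most $w/M^{11}$ number $O(w/M^{11})$ per transition, and $O(w/M)$ in total. Those with duration in~\eqref{eq:gap} number $O(\delta w)$.

An element of duration greater than $w/M$ meets more than $M^3$ epochs. If its run were steady, it would lie in a base or a wing. So its run is not steady in this epoch, but is steady in the $M^3-1$ preceding epochs or in the $M^3-1$ following ones. For a given list and segment between two critical steps, epochs of either kind are at least $M^3-1$ apart. This gives $O(M^2(k^2+M))=O(M^3)$ pairs of a run and an epoch. Each accounts for $O(w/M^4)$ entries and exits. Altogether $\mu=O(\delta w)$.

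\medskip
\emph{Bounding the payments.} Elements that are not genuine make $O(\delta w)$ payments. A genuine element that pays in an old episode exits in the same epoch, by a deletion to the left of the base of its run. One that pays in a new episode entered in the same epoch, by an insertion to the left of the base. Exchanges play no role here, because a list affected by an exchange has no steady run. We charge each payment to this operation, and no operation is charged twice.

Now carry out the mirror image of the construction, with the same $M$, segments and epochs. It charges only insertions and deletions to the right of the base of their run. So one of the two constructions makes at most $o'/2+O(\delta w)$ payments. This proves the bound on the length. The only kept diagonals ever omitted are the suspended ones.
\end{proof}

\begin{theorem}\label{thm:tame}
There is a tame sequence of length at most $2d-n+O(\delta n)$.
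\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:lists} to every bag. At time $\tau$, combine the triangulations of the rooms with $F_\tau$. By Lemma~\ref{lem:rooms}, this gives a local triangulation. When $F_\tau$ changes, perform that change and the critical steps of all bags concerned as one jump. The changes of $F_\tau$ add $O(k^2N)=o(n)$ to the length.

The values $w$ sum to at most $7n+N(\log\log n)^{O(1)}\le8n$. By Lemma~\ref{lem:ops}(a), the total length is at most $d+(d-n)+O(\delta n)$.

The first triangulation contains all but $O(\delta n)$ diagonals of $K_0\subseteq T_0$, so a jump of length $O(\delta n)$ reaches it from $T_0$. The same holds at the other end. A terminal diagonal $f$ changes only in these two jumps and at the two ends of $J_f$. Hence the sequence is tame.
\end{proof}

\section{Main result}

We now drop the assumptions made at the end of Section 2.

\begin{theorem}\label{thm:main}
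For every fixed $\epsilon>0$, there is a deterministic polynomial-time algorithm that, given triangulations $T,T'$ of a convex polygon with $|T\setminus T'|=m$, returns a flip sequence from $T$ to $T'$ of length at most
\[
\min\{2m,\ \ 2d(T,T')-m+\epsilon m\}.
\]
\end{theorem}

\begin{proof}
Cut the polygon along the common diagonals. By Fact~\ref{fact:fan}(b), both $d$ and $m$ are additive over the parts. Let $\delta$ be a sufficiently small multiple of $\epsilon$. Parts whose size is below a constant depending on $\delta$ are solved exactly, which suffices because $d\le2d-m$.

For the other parts, use Algorithm 1. By Theorem~\ref{thm:tame} and Lemma~\ref{lem:complete}, it returns at most $2d-m+\epsilon m$ flips for a part with parameters $d$ and $m$. By Lemma~\ref{lem:time}, it runs in polynomial time. Finally, return the shorter of the combined sequence and the sequence of at most $2m$ flips given by Fact~\ref{fact:fan}(a).
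\end{proof}

\begin{corollary}
For every fixed $\epsilon>0$, the flip distance between triangulations of a convex polygon, and hence the rotation distance between binary trees, can be approximated within a factor $4/3+\epsilon$ in deterministic polynomial time.
\end{corollary}

\begin{proof}
Since $m\le d$, the minimum in Theorem~\ref{thm:main} is at most
\[
\tfrac13\cdot2m+\tfrac23(2d-m+\epsilon m)\le(\tfrac43+\epsilon)d.\qedhere
\]
\end{proof}

\section{Extensions}

Theorem~\ref{thm:main} approximates the excess $d-m$ within a factor $2$, up to an additive $\epsilon m$. In particular, on inputs with $d\le(1+\eta)m$ its approximation factor is at most $1+\eta+\epsilon$.

The proof of Theorem~\ref{thm:width} uses only that $T$ and $T'$ are each non-crossing. It therefore applies to every planar graph given with a Hamiltonian cycle.

The running time depends very heavily on $\epsilon$, so the algorithm is of theoretical interest only. We do not claim that the factor $4/3$ is optimal.

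\end{document}
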